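# Positive scalar curvature on foliations: the continuous case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed aspherical topological manifold carries no foliation by leaves of positive scalar curvature, even if the foliation is only continuous in the transverse direction. The same holds for rationally essential manifolds and for enlargeable foliations. There is no spin assumption, and the holonomy groupoid need not be Hausdorff.

## 0. Introduction

Connes [Co] discovered that positive scalar curvature along the leaves of a foliation restricts the topology of the ambient manifold. Zhang [Z1], [Z2] extended to foliations the theorem of Gromov and Lawson [GL] on enlargeable manifolds, assuming that the manifold or the foliation is spin. Benameur and Heitsch [BH] treated spin foliations with Hausdorff homotopy groupoid. See also [G, §3.15] and [SYi].

These arguments differentiate the holonomy, through the Connes fibration or through transverse differential forms. The hypothesis, however, involves derivatives along the leaves only. Gromov and Hanke, in connection with a conjecture on domination of foliations, express doubt about foliations that are merely continuous transversally [GH, footnote 10]. We show that the enlargeability and asphericity obstructions need no transverse regularity beyond continuity.

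**Definition 0.1.** A *continuous foliation* $F$ on a closed topological $n$-manifold $M$ is given by an atlas with transition maps $(x,y)\mapsto(x'(x,y),y'(y))$, where $(x,y)\in\mathbf R^p\times\mathbf R^q$ and all $x$-derivatives of $x'$ exist and are continuous in $(x,y)$. Functions and leafwise tensors of this regularity are called *smooth*.

Let $g^F$ be a smooth leafwise metric, with scalar curvature $k^F$. For oriented $M$, as in [Z2], we call $(M,F)$ *enlargeable* if for every $\varepsilon>0$ some covering of $M$ has a continuous map to $S^n(1)$ that is constant outside a compact set, has nonzero degree, and is $\varepsilon$-Lipschitz along the leaves.

Our main result is the following.

**Theorem 0.2.** *Let $F$ be a continuous foliation on a closed connected oriented topological $n$-manifold $M$. If $k^F>0$ for some $g^F$, then*

(i) *$[M]$ maps to zero in $H_n(B\pi_1(M);\mathbf Q)$;*

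(ii) *$(M,F)$ is not enlargeable.*

**Corollary 0.3.** *No closed aspherical topological manifold, in particular no torus, carries a continuous foliation with $k^F>0$.*

The corollary follows by passing to the orientation cover. For a foliation with one leaf, (i) is the recent theorem of OpenAI [O1], and (ii) in all dimensions without spin is due to Bi and Zhu [BZ]. Our proof uses the cube inequality of [BZ].

There are two difficulties. Without a Bott connection, there is no adiabatic limit from which to obtain an ambient metric. Also, when the groupoid is not Hausdorff, as for the Reeb foliation, the covers of the leaves do not form a continuous family.

The main new step is Proposition 1.4. It enlarges $g^F$, keeping a weighted scalar curvature positive, until the holonomy is finite on a large scale. The enlargement adds the Fisher information metric of a moving probability distribution on the covers of the leaves. After that, the foliation can be compared with a smooth family of manifolds.

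Several ideas are borrowed. The weighted scalar curvature is Perelman's [P]. Enlarging a metric by a graph of prescribed mean curvature goes back to Schoen and Yau [SY]. Iterating such graphs, and telescoping their inverse metrics, comes from [O1], [O2]. Sections 1.5 and 1.7 adapt the parameter manifold and duality argument of [O1].

## 1. Proof of Theorem 0.2

Section 1.1 treats one enlargement of the metric. Sections 1.2–1.4 prove Proposition 1.4. Section 1.5 gives an obstruction for families, and Sections 1.6 and 1.7 reduce the theorem to it.

Passing to a double cover, we assume that $F$ is oriented. Put $\sigma=\min k^F$. All derivatives are taken along the leaves.

### 1.1. Stretching along a function

Fix a smooth positive leafwise density $\mu$, and let $\operatorname{div}$ be its divergence. If $\mu=e^{-f}d\mathrm{vol}_g$, set
$$S(g)=k_g+2\Delta_gf-|df|_g^2 .$$
For smooth functions $u$ and $\rho>0$, put
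$$\hat g=g+\rho\,du^2,\quad W=(1+\rho|du|^2)^{1/2},\quad Z=\nabla u/W,\quad\varphi=|Z|,\quad \sin\theta=\sqrt\rho\,\varphi .$$
Then $\cos\theta=1/W$, $|du|_{\hat g}=\varphi$, and
$$\hat g^{-1}=g^{-1}-\rho Z\otimes Z.\tag{1.1}$$
Set $A=W^{-1}\nabla^2u-\frac12Z(\rho)\,du^2$. Its norm is always taken in $\hat g$.

**Lemma 1.1.** *Where $du\ne0$, with $\nu=\nabla u/|du|$,*
$$\begin{aligned}S(\hat g)-S(g)\ge{}&2Z(\operatorname{div}\rho Z)+\rho(\operatorname{div}Z)^2-\nabla^2\rho(Z,Z)-\varphi^4|d\rho|^2\\&+\rho(\nu\varphi)^2+\sin^2\theta\,(\nu\theta)^2+\tfrac14\rho\big(|A|^2-(\nu\varphi)^2\big),\end{aligned}\tag{1.2}$$
*and each of the last three terms is nonnegative. For any function $\chi$ and vector $Y$,*
$$\big|(\hat\nabla^2\chi-\nabla^2\chi+\rho Z(\chi)A)(Y,Y)\big|\le|d\chi|\big(\varphi|d\rho(Y)||du(Y)|+|d\rho|\,du(Y)^2\big).\tag{1.3}$$

*Proof.* Let $\mathrm{II}$ be the second fundamental form of the level sets of $u$, and $\nabla^\top$ their gradient. Put
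$$a=-\nabla^\top\log|du|=-\nabla_\nu\nu,\qquad l=\nabla^\top\log\sqrt\rho,\qquad s=\sin^2\theta,$$
and $L(Y)=(\operatorname{div}Y)^2+2Y(\operatorname{div}Y)$. The Gauss equation and the variation of mean curvature give
$$S(g)=S^\top-|a|^2-|\mathrm{II}|^2-L(\nu),$$
where $S^\top$ is the weighted scalar curvature of the level sets with density $\mu/du$.

For $\hat g$, the term $S^\top$ is unchanged, $\nu$ and $\mathrm{II}$ are multiplied by $\cos\theta$, and $a$ becomes $a+s(l-a)$. Direct differentiation gives
$$\begin{aligned}L(\nu)-L(\cos\theta\,\nu)&=L(\sqrt\rho Z)+(\nu\theta)^2,\\ L(\sqrt\rho Z)&=2Z(\operatorname{div}\rho Z)+\rho(\operatorname{div}Z)^2-Z(Z\rho)-(Z\sqrt\rho)^2,\\ Z(Z\rho)&=\nabla^2\rho(Z,Z)+\varphi(\nu\varphi)(\nu\rho)-2s\langle a,l\rangle .\end{aligned}$$
Since $\cos\theta\,\nu\theta=\nu(\sqrt\rho\varphi)$, the difference $S(\hat g)-S(g)$ equals the first three terms of (1.2) plus
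$$\rho(\nu\varphi)^2+s(\nu\theta)^2+s|\mathrm{II}|^2+s(2-s)|a|^2+2s^2\langle a,l\rangle-s^2|l|^2 .$$
The last three terms here add up to at least $\frac12s|a|^2-\varphi^4|d\rho|^2$. Also
$$|A|^2=(\nu\varphi)^2+2\varphi^2\cos^2\theta\,|a|^2+\varphi^2|\mathrm{II}|^2 .$$
This proves (1.2).

For (1.3), contract $\hat g^{-1}d\chi$ with the difference of the Christoffel symbols, which is $\rho u_{ij}u_k+\frac12(\rho_iu_j+\rho_ju_i)u_k-\frac12\rho_ku_iu_j$. ∎

The consequences of (1.2) used below involve only continuous quantities, and are trivial where $u$ is locally constant. They therefore hold at critical points too.

**Lemma 1.2.** *Let $b$ be smooth. Let $H(x,t,s)$ be smooth for $t$ in an open interval $\mathcal I$ and $s\in[0,1]$. Suppose $\partial_tH\ge c>0$, and $H\to-\infty$, $+\infty$ uniformly at the lower and upper ends of $\mathcal I$. Then*
$$\operatorname{div}\rho Z=H(x,u-b,1/W)$$
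*has a smooth solution on $M$.*

*Proof.* We use the usual method for capillary graphs (cf. [K], [O2]). Work on the disjoint union of the leaves, which has bounded geometry. Apply the continuity method in uniform leafwise $C^{2,\alpha}$, starting from $b+\text{const}$ and scaling its residual to zero.

The linearization has strictly negative zeroth order coefficient, so it is invertible. Comparison with $b+\text{const}$ keeps $u-b$ in a compact subset of $\mathcal I$.

For an interior gradient bound, let $\zeta$ be a cutoff, and differentiate the equation along $\nabla u$ at a maximum of $\zeta^2|du|$. There $\nabla|du|=-2|du|\nabla\log\zeta$. The principal coefficients are $O(1/W)$, and the remaining Hessian terms are absorbed by the square in Bochner's formula. This gives $c|du|^2\le C\zeta^{-2}(1+|du|)$. The De Giorgi and Schauder estimates [GT] then bound all derivatives.

By the maximum principle, solutions with these bounds are unique on every covering of a leaf. If $x_k\to x$, the solutions near $x_k$ subconverge to such a solution on the universal cover of the leaf through $x$. This limit is the lift of $u$. So $u$ and its derivatives are continuous on $M$. ∎

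**Lemma 1.3.** *Given a smooth $b$ and $\tau,L,\Lambda>0$, there is $u$ with $|u-b|<\tau$ such that $\hat g=g+\Lambda^2du^2$ and $X=\Lambda Z$ satisfy*
$$S(\hat g)\ge S(g)-\pi^2\tau^{-2}L\,|X(b)|\quad\text{wherever }|db|\le L .$$
*Moreover $|du|_{\hat g}\le1/\Lambda$.*

*Proof.* Solve $\operatorname{div}X=h(u-b)$ with $h(t)=\frac{\pi L}\tau\tan\frac{\pi t}{2\tau}$. By (1.2) and $X(u)\ge0$, the change in $S$ is at least $h^2-2h'|X(b)|$. Now use $2h'=\pi^2L/\tau^2+h^2/L$ and $|X(b)|\le L$. ∎

### 1.2. Moving a distribution on the sheets

From now on $\mu$ is the volume density of $g^F$, so that $S(g^F)=k^F$.

A *sheet space* is a finite disjoint union $\Omega$ of products $K\times V$, with a foliated local homeomorphism $\Omega\to M$ that is trivial on fundamental groups. Here $V$ is a $q$-disc, and the plaques $K\times\{y\}$ are connected and have bounded diameter for $g^F$. The points of $\Omega$ over $x$ are the *sheets* at $x$.

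**Proposition 1.4.** *There are $N$ and $\vartheta>0$ with the following property. For every $\varepsilon>0$ there are*

- *a smooth leafwise metric $g\ge g^F$ with $S(g)\ge\sigma/2$;*
- *a sheet space $\Omega$;*
- *a continuous compactly supported $f:\Omega\to[0,\infty)$ that is $\varepsilon$-Lipschitz along the leaves for $g$,*

*such that at each point of $M$ at most $N$ sheets have $f>0$, and some sheet has $f\ge\vartheta$.*

Fix a regular atlas $O_1,\dots,O_m$. Each $O_i$ is relatively compact in a larger chart, and a plaque meets at most one plaque of any other chart. Fix smooth $\chi_i\ge0$, compactly supported in $O_i$, with $\sum\chi_i^4=1$.

For $z$ in the transversal of $O_i$, let $K_z$ be a large ball about $z$ in the universal cover of its leaf. For a small disc $V_z$, the covering map extends to $K_z\times V_z\to M$ (cf. [CC]). Choose finitely many $z$, and transverse partitions of unity $\lambda_z$ subordinate to the $V_z$, of multiplicity at most $q+1$. This defines a sheet space $\Omega$. A function $w$ compactly supported in $O_i$ has a *standard lift*, namely the functions $\sqrt{\lambda_z}\,w$ on the central plaques.

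The radius of $K_z$ is chosen last, so large that no support below approaches its boundary. **No constant will depend on this radius or on the $\lambda_z$.**

A *state* $\psi$ is a finite family of nonnegative smooth compactly supported functions on $\Omega$ with $\|\psi(x)\|=1$ for all $x\in M$. The $\ell^2$ norm runs over the members and over the sheets at $x$. The *energy* of $\psi$ is $\|d\psi\|_g^2$. Its *amplitude* is the function on $\Omega$ given by the $\ell^2$ norm over the members. The initial state $\psi_0$ is the standard lift of the functions $\chi_i^2$.

Choose $0<c_0\le1$ with
$$c_0\big(m\max\|d\psi_0\|^2+48pm^3\big)\le\sigma/8 .$$
Put
$$c(t)=c_0(1+t)^{3/4},\qquad\eta=\frac{c_0}{512p},\qquad\beta=\tfrac12-\eta,\qquad\kappa=\eta/2 .$$

**A step in $O_i$.** The data are a state, a metric $g_0$, and numbers $0<\delta\le1$ and $c\ge c_0$. Over $O_i$, the state is given by finitely many functions $w_1,\dots,w_k$, each extended by zero in the transverse direction.

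Take cutoffs $\zeta,\zeta'$ compactly supported in $O_i$, with $\zeta=1$ near $\operatorname{supp}\chi_i$ and $\zeta'=1$ near $\operatorname{supp}\zeta$. For small $\varepsilon_1,\varepsilon_2>0$, put
$$\tilde w_j=\zeta'w_j+\varepsilon_1,\qquad\chi=(\chi_i^4+\varepsilon_2)^{1/4},\qquad\rho=\delta\chi^4 .$$
By Lemma 1.2, solve successively on $M$, with $u_j>0$ and $g_j=g_{j-1}+\rho\,du_j^2$,
$$\operatorname{div}\rho Z_j=cD_j-\beta\rho\frac{P_j}{u_j},\qquad D_j=\frac{u_j^2-\tilde w_j^2}{2u_j},\qquad\rho P_j=2(1-\cos\theta_j).\tag{1.4}$$
Here $Z_j,\theta_j,\varphi_j,A_j$ are formed from $u_j$ and $g_{j-1}$.

Replace $w_j$ by $(1-\zeta)w_j+\zeta u_j$. To keep supports compact, split this function into its multiples by $\lambda$ and $(1-\lambda^2)^{1/2}$. Here $\lambda$ is a transverse cutoff for the sheet, equal to one on all plaques where $w_j\not\equiv0$. The first part stays on the sheet. The second is supported in $O_i$, and its standard lift becomes a new member. The splitting changes neither norm nor energy. Finally divide by the norm, to obtain a state.

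Away from $\operatorname{supp}\chi_i$, we have $u_j\to\tilde w_j$ smoothly as $\varepsilon_2\to0$, by induction on $j$. Indeed, $\rho$ is a small constant there, and $\varepsilon_1\le u_j\le\max\tilde w_j$. After rescaling the metric by $\rho^{-1}$, the interior gradient bound makes (1.4) uniformly elliptic. Its zeroth order term is strictly monotone. Comparison with the formal expansion of $u_j$ in powers of $\rho$, followed by Schauder estimates, gives the convergence.

At each step we take $\varepsilon_2$, and then $\varepsilon_1$, as small as needed, and omit the resulting arbitrarily small errors. Thus we may ignore the step outside the interior of $\{\zeta=1\}$. Inside it, we write $w_j$ for $\tilde w_j$, remembering that $\|w\|\ge1$.

**A cycle.** Starting from $(g,\psi)$ at time $t$, make $m$ copies of $\psi$. Apply the step in $O_i$ to the $i$-th copy, for $i=1,\dots,m$, with $c=c(t+\delta)$ and always with the latest metric. The union of the resulting states, multiplied by $m^{-1/2}$, is the state at time $t+\delta$.

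We run cycles with $\delta=\delta_1$ up to a time $T_1$. We then run cycles with $\delta=\delta_2\le\delta_1$ for a further time $T$.

### 1.3. The curvature estimate

All estimates here are at a fixed point of $M$. Constants $C$ depend only on $g^F$, the atlas, the $\chi_i$ and $c_0$. Constants $C_T$ may also depend on the total time. We write $|\cdot|_F$ for the norm of $g^F$.

Consider one step, in a cycle that starts with the metric $g$. Put
$$r_j=w_j/u_j,\quad h_j=\varphi_j^2/u_j,\quad R=\|u\|,\quad I_w=\|dw\|_g^2,\quad I=\|du\|^2_{g_k},\quad J=\sum P_j,$$
$$d_j^2=r_j^2\varphi_j^2-2r_jZ_j(w_j)+|dw_j|_g^2 .$$
Since $g_{j-1}\ge g$, the number $d_j$ bounds both $|r_jZ_j-\nabla^gw_j|_g$ and $\big|r_j\varphi_j-|dw_j|_g\big|$. Also $\varphi_j^2\le P_j\le\min(2,W_j)\varphi_j^2$.

In a $g_0$-orthonormal basis, put $Y_j=\rho Z_j\otimes Z_j$. By (1.1), $\rho I=\sum\operatorname{tr}Y_j$ and $g_{j-1}\ge1+\sum_{l<j}Y_l$. Since $\rho P_j\ge\rho\varphi_j^2+\frac14(\rho\varphi_j^2)^2$, we get $\rho(J-I)\ge\frac14|\sum Y_j|^2$. Hence
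$$J-I\ge\rho I^2/4p.\tag{1.5}$$
Define the *gain* of the step by
$$\gamma=\rho\big(\|\operatorname{div}Z\|^2+\|A\|^2+\|h\|^2\big)+\sum d_j^2+(J-I),$$
and put $e=\sum u_jZ_j(\rho)$.

**Lemma 1.5.** *One has*
$$S(g_k)-S(g_0)\ge cI/R^2-cI_w+\kappa\gamma+\tfrac c4(J-I)-\mathcal E,\tag{1.6}$$
*where*
$$\mathcal E=\sum_j\Big(\nabla^2_{g_{j-1}}\rho(Z_j,Z_j)+2\beta h_j\cos\theta_j\,Z_j(\rho)+\varphi_j^4|d\rho|^2\Big)+\mathcal E' .$$
*Here $\mathcal E'=-2Ie/R^2$ if $R^2\ge\frac12$, and $\mathcal E'=C\delta\chi^2I$ otherwise.*

*Proof.* Insert (1.4) into (1.2), omitting the index $j$. First,
$$2Z(D)=(1+r^2)W\varphi^2-2rZ(w)\ge P-|dw|_g^2+d^2 .$$
Next put $\xi^2=\rho(\nu\varphi)^2+\sin^2\theta(\nu\theta)^2$. We have $Z(\rho P)=2\sqrt\rho\,\varphi^2\,\nu\theta$ and $\nu\theta=\cos\theta\,\nu(\sqrt\rho\varphi)+\sin^2\theta\,\nu\theta$. Therefore
$$-2\beta Z(\rho P/u)\ge-4\beta\sqrt\rho\,h\xi+2\beta\rho h^2-2\beta h\cos\theta\,Z(\rho).$$
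Moreover
$$\xi^2-4\beta\sqrt\rho\,h\xi+2\beta\rho h^2\ge(1-\sqrt{2\beta})(\xi^2+2\beta\rho h^2)\ge\eta(\xi^2+\tfrac12\rho h^2).$$
Sum over $j$. With $Q=\rho\|\operatorname{div}Z\|^2$ and $a=c(1-R^2)/2$, it remains to prove
$$(1-\eta)Q\ge2aI/R^2-\tfrac c2(J-I)-\mathcal E'.\tag{1.7}$$
Multiplying (1.4) by $u_j$ and summing gives
$$-\rho\sum u_j\operatorname{div}Z_j\ge a+\beta\rho J+e.\tag{1.8}$$

If $R^2\ge\frac12$, put $\lambda=I/R^2$ and complete the square:
$$(1-\eta)Q\ge2\lambda(a+\beta\rho J+e)-\frac{\rho\lambda^2R^2}{1-\eta}\ge\frac{2aI+2Ie}{R^2}-8\eta\rho I^2 .$$
Now (1.7) follows from (1.5).

If $R^2<\frac12$, then $a\ge c/4$. Since $e^2\le CR^2\delta^2\chi^6I$, (1.8) gives
$$(1-\eta)Q\ge(1-2\eta)\frac{(a+\beta\rho J)^2}{\rho R^2}-C\delta\chi^2I .$$
For $\rho I\le c/16$, we have $(1-2\eta)a^2\ge2a\rho I$. For $\rho I\ge c/16$, (1.5) gives $J\ge(1+8\eta)I$, and so
$$(1-2\eta)(a+\beta\rho J)^2\ge4(1-2\eta)a\beta\rho J\ge2a\rho I .$$
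In both cases (1.7) follows. ∎

We record how the gain controls a step. By (1.4),
$$c\|D\|\le\rho\|\operatorname{div}Z\|+\rho\|h\|+\|Z\rho\| .$$
Also $|u_j-w_j|\le2|D_j|$ and $(r_j-1)^2\varphi_j^2\le2|D_j|h_j$. Put $\mathbf d=\|(d_j)\|+\|((r_j-1)\varphi_j)\|$. Using $\delta\chi^2I\le\delta+\rho I^2$, we obtain
$$c^2\|u-w\|^2\le C\delta\big(\gamma+\rho\|Z\|_F^2\big),\tag{1.9}$$
$$\mathbf d^2\le C(\gamma+\delta),\quad\|Z-\nabla^gw\|_g\le\mathbf d,\quad J\le4(I_w+\mathbf d^2),\quad I_w\le2I+2\mathbf d^2.\tag{1.10}$$

Let $G$ be the sum of $\gamma$, and $\mathcal J$ the sum of $\delta J$, over all steps. In each cycle some step, marked by $*$, has $\rho\ge\delta/m$. Thus (1.5) and (1.10) give
$$\delta I_*^2\le C\gamma_*,\qquad\mathcal J\le C_T(1+G^{1/2})+C\delta_1G.\tag{1.11}$$

**Proposition 1.6.** *For every $T_1$ there is $\delta_1$ such that, for every $T$ and all sufficiently small $\delta_2$, the final metric satisfies*
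$$S\ge3\sigma/4+\kappa G/2 .$$

*Proof.* Follow the quantity $S-mc\|d\psi\|^2$. Normalizing $u$ gives energy at most $I/R^2$, and later stretching only lowers energies. So (1.6) can be summed over the cycles, once we pay for the increase of $c$.

That increase costs at most $2m\delta c'(t)(I_*+\mathbf d_*^2)$ in one cycle. By (1.5), the spare term $\frac c4(J_*-I_*)$ reduces this cost to
$$16pm^3\delta\,c'(t)^2/c(t)+C\delta(\gamma_*+\delta).$$
The first terms add up to at most $48pm^3c_0$. Hence
$$S\ge7\sigma/8+\kappa G-\mathrm{Err},\tag{1.12}$$
where $\mathrm{Err}$ is the sum of all the $\mathcal E$ and all the terms $C\delta(\gamma_*+\delta)$. We estimate it in two ways.

*A crude bound.* Number all the rank one stretchings consecutively, with data $\delta_j,\chi_j,\rho_j,u_j,Z_j,g_j$. By (1.1),
$$\sum_{j>l}\rho_jZ_j\otimes Z_j\le g_l^{-1},\qquad\sum_{l<j}\rho_l\,du_l^2\le g_{j-1}.\tag{1.13}$$
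Up to $C\mathcal J$, the Hessian terms in $\mathrm{Err}$ are bounded by
$$C\sum_j\delta_j\chi_j^3\,\big|\nabla^2_{g_{j-1}}\chi^{(j)}(Z_j,Z_j)\big|,$$
where $\chi^{(j)}$ is the unregularized cutoff of the relevant chart. Expand each Hessian by (1.3) over the earlier stretchings $l<j$. The Hessian for $g^F$ contributes at most $C\mathcal J$.

By (1.13) and Hölder's inequality,
$$\sum_l\rho_l|Z_l|_F|A_l|\le CG^{1/2},\qquad\sum_{j>l}\delta_j\chi_j^3|Z_j|_{g_l}^2\le C\mathcal J^{1/4}.$$
So the terms containing $A_l$ contribute at most $CG^{1/2}\mathcal J^{1/4}$. Each remaining term is bounded by a constant times
$$\delta_l\delta_j\chi_l^3\chi_j^3\big(\varphi_l|Z_j|_F|du_l(Z_j)|+du_l(Z_j)^2\big)\le C\delta_l\varphi_l^2\,\rho_j|Z_j|_F^2+C(\delta_l\rho_j+\delta_j\rho_l)\,du_l(Z_j)^2 .$$
By (1.13), the double sum of these is at most $C\mathcal J$.

The terms containing $h_j$ contribute at most $CG^{1/2}\mathcal J^{1/2}$. The terms $\varphi_j^4|d\rho|^2$ contribute at most $C\mathcal J$, since $\rho\varphi_j^2\le1$. Finally $|\mathcal E'|\le C\delta(I+\chi^3I^{3/2})$, whose sum is at most $C\mathcal J+C_TG^{3/4}$. With (1.11), this gives
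$$|\mathrm{Err}|\le C_T(1+G)^{3/4}+C\delta_1^{1/2}G.\tag{1.14}$$

*Cancellation when $G$ is bounded.* Suppose $G\le G_0$. We claim that the contribution to $\mathrm{Err}$ of the last stage tends to zero with its step length $\delta$, uniformly for fixed $G_0$ and total time.

By (1.9)–(1.11), $\mathcal J$ and $\mathbf d$ are bounded, $\sum\delta\mathbf d^2=O(\delta)$, and both $\delta J$ and $\|u-w\|$ are $O(\delta^{1/2})$. In particular $R^2\ge\frac12$. Within a cycle, the metrics agree up to a factor $1+O(\delta^{1/2})$, and $\cos\theta_j=1+O(\delta^{1/2})$. By (1.3), the Hessians of the $\chi_i$ are bounded, and vary by $O(\delta^{1/4})$ within a cycle.

We may therefore replace each Hessian term by $\sum_j\nabla_g^2\rho(\nabla^gw_j,\nabla^gw_j)$. The total change is at most
$$O(\delta^{1/4})\mathcal J+O(1)\sum\delta\,\mathbf d\,(J+I_w)^{1/2}=o(1).$$
The replaced terms add up to zero in each cycle. Indeed, all $m$ steps start from the same state, and $\sum_i\chi_i^4=1$.

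For the terms containing $h_j$, we may replace $h_j\cos\theta_jZ_j$ by $|Z_j|_g^2Z_j/u_j$. Truncate this vector to
$$\Theta_L(u_j,Z_j)=|Z_j|_g\min(|Z_j|_g/u_j,L)\,Z_j .$$
The total truncation error is at most
$$CL^{-1/2}\sum\delta\chi^3\|h\|^{3/2}J^{1/4}\le CL^{-1/2}G^{3/4}\mathcal J^{1/4}.$$
For $L\ge1$, the derivatives of $\Theta_L(u,Z)$ are bounded by $CL^2|Z|$. So for fixed $L$ we may replace $\Theta_L(u_j,Z_j)$ by $\Theta_L(w_j,\nabla^gw_j)$, at total cost $o(1)$. These terms again cancel in each cycle. Now let $L\to\infty$.

Since $\sum w_j\,dw_j=0$, we have $|e|\le C\delta\chi^3(\mathbf d+\|u-w\|J^{1/2})$. Cauchy–Schwarz and $\sum\rho I^2\le CG$ show that $\sum|\mathcal E'|=o(1)$. Also $\sum\varphi_j^4|d\rho|^2\le C\sum(\delta J)^2=o(1)$, and $\sum\delta(\gamma_*+\delta)=o(1)$. This proves the claim.

*Choice of the step lengths.* First consider the run up to time $T_1$, with total gain $G_1$. Use (1.14) when $G_1$ is large, and the claim otherwise. For small $\delta_1$, the error of this run is then at most $\sigma/16+\kappa G_1/2$. We also require $C\delta_1^{1/2}\le\kappa/4$ in (1.14).

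Now fix $T$. By (1.14), there is $G_0$ such that $|\mathrm{Err}|\le\kappa G/2$ whenever $G\ge G_0$. When $G\le G_0$, the second stage contributes at most $\sigma/16$, provided $\delta_2$ is small. The result follows from (1.12). ∎

### 1.4. Proof of Proposition 1.4

Choose a partition of unity $\omega_i$ supported in $\{\chi_i^4>1/2m\}$. Choose $r_0>0$ so that leafwise balls of radius $2r_0$ lie in plaques, and $\chi_i^4>1/4m$ within distance $r_0$ of $\operatorname{supp}\omega_i$. These properties persist when the metric grows. Let $S_1$ be a large constant, specified below in terms of $r_0$, $m$, the $\chi_i$ and $\sigma$.

Call a point *good* if the final metric $g$ has $S<S_1+1$ there. At good points, $G\le2(S_1+1)/\kappa$.

Let $\Psi_1$ be the amplitude at time $T_1$. In each cycle of the second stage, let $U_i$ be the amplitude of the $i$-th copy before normalization. Taking amplitudes does not increase $\ell^2$ distances. So (1.9) and (1.13) give
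$$\|U_i-\Psi_1\|\le C(1+G)^{1/2}\Big(\int_{T_1}^\infty c(t)^{-2}dt\Big)^{1/2}.$$
Choose $T_1$ so that this is at most $1/4$ at good points. Then choose $\delta_1$ by Proposition 1.6.

Supports grow by at most one plaque per cycle. Tracing chains of plaques backwards, we see that at most $N_1$ sheets at any point have $\Psi_1>0$. The number $N_1$ depends only on $m$, $q$ and $T_1/\delta_1$. In particular it is independent of $T$.

Let $\bar U_i$ be the average of $U_i$ over the second stage. The final metric dominates the sum of $\delta_2\chi_i^4\|dU_i\|^2$ over these cycles, as a quadratic form. Hence
$$\|d\bar U_i(v)\|\le\chi_i^{-2}T^{-1/2}|v|_g.\tag{1.15}$$
At good points, (1.9) gives $\|\bar U_i-\bar U_{i'}\|\le T^{-1/2}$ if $\delta_2$ is small.

Put $\Psi=\sum\omega_i\bar U_i$, and let $x$ be within distance $r_0$ of a good point $x_0$. By (1.15), the $\bar U_i(x)$ with $x\in\operatorname{supp}\omega_i$ agree up to $CT^{-1/2}$. Since $\sum d\omega_i=0$, we get $|d\Psi|\le CT^{-1/2}$ at $x$. For large $T$, also $\|\Psi(x)-\Psi_1(x_0)\|\le\frac12$. Thus $\|\Psi(x)\|\le2$, and some sheet at $x$ has
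$$\Psi\ge2\vartheta_1:=\tfrac12N_1^{-1/2}.$$

Elsewhere the curvature is large, and we can stretch the charts themselves. Define
$$b_0(x)=\max\Big(0,\ \sup_{x'}\big\{\min(1,S_1+1-S(x'))-\operatorname{dist}_g(x,x')/r_0\big\}\Big),\qquad b_i=(1-b_0)\chi_i ,$$
using leafwise distance. These $m+1$ functions are continuous. Their leafwise Lipschitz constants are bounded in terms of $r_0$ and the $\chi_i$, and they are constant on $\{S<S_1\}$.

After an arbitrarily small smoothing, apply Lemma 1.3 to each of them, with $\tau=1/8m$ and large $\Lambda$. We get functions $b_i'$ with $|b_i'-b_i|<\tau$ and arbitrarily small gradients. The loss in $S$ is at most a constant $C_0$, and is arbitrarily small on $\{S<S_1\}$. The constant $C_0$ depends only on $r_0$, $m$ and the $\chi_i$. Taking $S_1=C_0+\sigma$ leaves $S\ge\sigma/2$.

Adjoin the charts $O_i$ to $\Omega$, and set
$$f=(b_0'-\tau)_+(\Psi-\vartheta_1)_+\ \text{ on the old }\Omega,\qquad f=(b_i'-\tau)_+\ \text{ on }O_i .$$
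At most $4\vartheta_1^{-2}+m$ sheets at a point have $f>0$. Everywhere, either $b_0\ge\frac12$ or some $b_i\ge1/2m$. So some sheet has $f\ge\min(\vartheta_1/4,1/4m)$. Taking $T$ and $\Lambda$ large makes $f$ $\varepsilon$-Lipschitz. ∎

### 1.5. An obstruction for continuous families

We use the following case of [BZ, Theorem B]. Let $X$ be a compact oriented smooth $d$-manifold with boundary, with a metric and a density satisfying $S\ge\sigma'$. Suppose a smooth map $(X,\partial X)\to([-1,1]^d,\partial[-1,1]^d)$ has nonzero degree. If $\ell_j$ is the distance between the preimages of the $j$-th pair of opposite faces, then
$$\sigma'\le8\pi^2\sum\ell_j^{-2}.\tag{1.16}$$
This is their statement for $\lambda=-1$, where their weighted curvature is at least $S$.

Let $\pi:E\to B$ be a submersion of oriented topological manifolds, with smooth $p$-dimensional fibres in the sense of Definition 0.1. Suppose the fibres have smooth metrics and densities with $S\ge\sigma'$. Let $\Xi:E\to\mathbf R^d$ be continuous and fibrewise Lipschitz, with $\sum_j|d\Xi_j|^2\le\varepsilon^2$. For $E'\subset E$, write
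$$E'[\tau]=\{(\pi(z),w):z\in E',\ \|w-\Xi(z)\|_\infty\le\tau\}\subset B\times\mathbf R^d .$$

**Proposition 1.7.** *Let $E_0\subset E$ be compact, with frontier $\partial E_0$. Let $\mathcal O$ be an open neighbourhood of $E_0[\tau]$. Suppose a class $\omega\in H^{\dim E}(\mathcal O;\mathbf Q)$ is supported in a closed subset of $\mathcal O$ disjoint from $(\partial E_0)[\tau]$, and $\int_{E_0}(\pi,\Xi)^*\omega\ne0$. Then*
$$\sigma'\le C_p\,\varepsilon^2/\tau^2,$$
*where $C_p$ depends only on $p$.*

*Proof.* The class $\omega$ is dual to a locally finite $(d-p)$-cycle in $\mathcal O$ that avoids $(\partial E_0)[\tau]$. Keep its finitely many simplices that meet $E_0[\tau]$. By Thom's theorem [T], a multiple of this relative cycle is represented by a map
$$(\alpha,w):Q\to\mathcal O\setminus(\partial E_0)[\tau],$$
where $Q$ is a compact oriented smooth manifold whose boundary maps outside $E_0[\tau]$. Extend $Q$ by a collar.

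The fibre product $E_Q=Q\times_BE$ has dimension $d$. Consider $\Xi'=\Xi-w:E_Q\to\mathbf R^d$ on the compact set $\mathcal D$ lying over the original $Q$ and over $E_0$. On its frontier, $\|\Xi'\|_\infty>\tau$. The degree of $\Xi'$ at $0$ is the intersection number with $Q$, so it is nonzero.

Near $\mathcal D$, the family $E_Q\to Q$ can be smoothed. Embed it fibrewise in $Q\times\mathbf R^k$, using finitely many charts. Locally it is then the graph of a function that is smooth along the fibres and continuous in the parameter. Mollify in the parameter, one chart after another. Normal projection identifies the new fibres with the old ones. The metric, the density and $\Xi'$ can then be smoothed, with arbitrarily small losses in their fibrewise bounds.

Choose a horizontal distribution, and give $Q$ a very large metric. For the product density, the weighted scalar curvature of the total space converges to that of the fibres. The horizontal derivatives of $\Xi'$ tend to zero.

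Extend all data from a neighbourhood of $\mathcal D$ to a closed manifold, by doubling. Apply Lemma 1.3 to each $\Xi'_j$, with width $\tau/2$, $L=2\varepsilon$ and large $\Lambda$. By (1.1), the vertical parts of the vector fields $X_j$ have total squared length at most $p$. Hence $\sum|X_j(\Xi_j')|\le2\sqrt p\,\varepsilon$ on $\mathcal D$. The total loss there is at most $16\pi^2\sqrt p\,\varepsilon^2/\tau^2$, independently of $d$ and $\Lambda$.

The new map $(u_1,\dots,u_d)$ has nonzero degree over $[-\tau/4,\tau/4]^d$, and $|du_j|\le1/\Lambda$. Restrict it to a smooth domain in $\mathcal D$ containing the preimage of this cube, and clamp its coordinates smoothly. Apply (1.16) and let $\Lambda\to\infty$. ∎

### 1.6. Small sets and their coverings

Take $g,\Omega,f$ from Proposition 1.4. Let $\Phi^0(x)\in\mathbf R^N$ list the positive values of $f$ at $x$ in decreasing order, padded with zeros. This map is continuous and leafwise $\varepsilon$-Lipschitz in the maximum norm. Put $\eta_0=\vartheta/5N$.

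Suppose $\Phi^0$ stays within $\eta_0$ of a fixed vector on a connected set $U$. Consider a sheet with $f\ge\vartheta$ at a point of $U$. Below it, the list, with a final zero appended, has a gap of size at least $\vartheta/N$. That gap remains at least $\eta_0$ throughout $U$. Therefore:

> $(*)$ The sheets above the gap form a finite covering of $U$, contained in $\{f\ge\eta_0\}\subset\Omega$.

Let $W_x$ be the component through $x$, in the leaf topology, of $\{\|\Phi^0-\Phi^0(x)\|_\infty\le\eta_0/2\}$. By $(*)$, it is covered by a closed subset of $\operatorname{supp}f$ in a single plaque. So it is compact in its leaf. Also by $(*)$, a small compact connected leafwise neighbourhood of $W_x$ has finite holonomy group $H$.

Local Reeb stability (cf. [CC]) now gives an open neighbourhood of $W_x$ of the form $(\widetilde W\times V)/H$. Here $V$ is a connected open subset of $\mathbf R^q$, and $H$ acts effectively on $V$. We call this neighbourhood a *box*.

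Shrink $V$ so that $(*)$ applies to the box. Shrink it further so that the following holds. If a sheet has $f\ge\vartheta$ somewhere and is continued along paths in $\widetilde W\times V$, then its transverse coordinate is a fixed injective function of $y\in V$. This is possible because only finitely many holonomy germs are involved.

Choose continuous functions $\lambda_k\ge0$ on the transversals of $\Omega$, with very small supports and multiplicity at most $q+1$, such that $\max_k\lambda_k=1$ on $\operatorname{supp}f$. Let $\Phi^1$ be the ordered list of the values $f\lambda_k$. Set
$$\Phi=(\Phi^0,\Phi^1):M\to\mathbf R^{N'},\qquad N'=N(q+2).$$
Call a connected open set *small* if $\Phi$ oscillates on it by less than $\eta_1=\vartheta/20N'$.

Apply the argument for $(*)$ to $\Phi^1$. It shows that every small set has a connected finite covering contained in $\operatorname{supp}f\cap(K\times\operatorname{supp}\lambda_k)$, for some component of $\Omega$ and some $k$. In particular, its fundamental group has finite image in $\pi_1(M)$.

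If the supports of the $\lambda_k$ are small enough, *every small set lies in a box*. Otherwise, take a sequence of counterexamples with shrinking supports. Their finite coverings subconverge to a compact connected subset of one plaque. Its image lies in some $W_x$, and the box around $W_x$ gives a contradiction.

For small $U$, let $\hat U$ be a component of its preimage in $\widetilde W\times V$. On $\hat U$, write $\hat x\sim\hat x'$ if the two points have the same coordinate $y$.

Neither the covering $\hat U\to U$ nor this relation depends on the box. Indeed, Newman's theorem [N] says that a nontrivial periodic homeomorphism of $V$ is not the identity on any nonempty open set. So a loop in $U$ lifts to $\hat U$ exactly when it preserves the germ of $y$. Both this condition and the relation $\sim$ can be tested with the transverse coordinate of any sheet that has $f\ge\vartheta$ at a point of $U$.

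It follows that, for small sets $U\subset U'$, the covering $\hat U$ is a component of the preimage of $U$ in $\hat U'$, and the relations agree.

### 1.7. The nerve, and the end of the proof

Fix a periodic triangulation of $\mathbf R^{N'}$ with mesh much smaller than $\eta_1$. Take the barycentric coordinates of its barycentric subdivision, subtract $1/(2N'+2)$, take positive parts, and normalize. This gives a Lipschitz partition of unity $t_s$, indexed by the simplices $s$. Each $t_s$ is compactly supported in the open star of $s$.

Consider the pairs $v=(s,U_v)$, where $U_v$ is a component of the preimage under $\Phi$ of the open star of $s$, and $t_s\circ\Phi\not\equiv0$ on $U_v$. There are finitely many. Order them by inclusion of the stars and of the sets $U_v$. Let $\mathcal N$ be the order complex, of dimension at most $N'$. The functions $t_s\circ\Phi$ define a map $\phi:M\to\mathcal N$.

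From now on, constants $C$ depend only on $N'$ and $\eta_1$, and not on $\varepsilon$.

**Proposition 1.8.** *If $\varepsilon$ is small enough, then $\phi_*[M]=0$ in $H_n(\mathcal N;\mathbf Q)$. The bound on $\varepsilon$ does not depend on the $\lambda_k$.*

*Proof.* Suppose $\xi\in H^n(\mathcal N;\mathbf Q)$ has $\int_M\phi^*\xi\ne0$. We construct data for Proposition 1.7.

*The parameter manifold.* Let $\mathcal C$ be the finite category whose objects are the vertices $v$, and whose morphisms are the lifts $\hat U_v\to\hat U_{v'}$ of inclusions, for $v\le v'$. Let $\mathcal M$ be an open regular neighbourhood, in some $\mathbf R^e$, of the $(2N'+2)$-skeleton of $B\mathcal C$. It maps to $\mathcal N$.

Fix $v$. The union $U^+$ of the $U_{v'}$, over the vertices $v'$ within distance three of $v$, is small. Let $H$ be the deck group of $\hat U^+$. The components of the preimages of these $U_{v'}$ in $\hat U^+$ form an order complex $\hat{\mathcal N}$. The map $\phi$ lifts locally to a map $\hat\phi$ into $\hat{\mathcal N}$.

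The part of $\mathcal M$ lying near $v$ has a principal $H$-covering $\hat{\mathcal M}$. Its points include a compatible choice of lifts of the relevant $\hat U_{v'}$ into $\hat U^+$. There is an equivariant map $r:\hat{\mathcal M}\to\hat{\mathcal N}$.

Before passing to the skeleton, the fibres of $r$ are products of contractible nerves of groupoids. After passing to the skeleton, they are $(N'+1)$-connected. By the Vietoris–Begle theorem, the preimage under $r$ of a contractible open set near $v$ has the homology of a point through degree $N'+1$.

For $a\in\hat{\mathcal M}$ and $b\in\hat{\mathcal N}$, define
$$o(a,b)=\max_{v'}\min(r(a)_{v'},b_{v'}),$$
using barycentric coordinates. By the compatibility proved in Section 1.6, the local quotients
$$\{(a,b):o(a,b)>0\}/H,\qquad\{(a,\hat x):o(a,\hat\phi(\hat x))>0\}/H$$
glue to spaces $Y$ and $E$ over $\mathcal M$, with a proper map $E\to Y$. The space $E$ is locally homeomorphic to $\mathcal M\times M$.

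Let $B$ be the quotient of $E$ by $(a,\hat x)\sim(a,\hat x')$ for $\hat x\sim\hat x'$. Over each small open subset of $\mathcal M$, it is an open subset of the product with $V$. So $B$ is a Hausdorff oriented topological manifold. The map $E\to B$ is a submersion whose fibres are locally leaves of $F$. They satisfy $S\ge\sigma/2$.

*A compactly supported class.* Put $\theta_0=1/(2N'+2)$ and $Y'=\{o>\theta_0\}\subset Y$. Let $\varpi:Y'\to\mathcal N$ be the projection.

The fibre of $\varpi$ over the image of $b$ is the quotient of $r^{-1}(O_b)$ by a finite group, where
$$O_b=\bigcup_{v':\,b_{v'}>\theta_0}\{b':b'_{v'}>\theta_0\}.$$
Every intersection of sets in this union is star-shaped about a barycentre. Thus $O_b$ is contractible.

Poincaré duality in the fibres gives $R^j\varpi_!\mathbf Q=0$ for $e-N'\le j<e$. It also gives $R^e\varpi_!\mathbf Q=\mathbf Q$, by integration over $r^{-1}(O_b)$. By the Leray spectral sequence, $\xi$ is the fibre integral of a class $\omega_0\in H_c^{n+e}(Y';\mathbf Q)$. The sets $r^{-1}(O_b)$ are the fibres over $M$ of the preimage of $Y'$ in $E$. Hence
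$$\int_E\omega_0=\pm\int_M\phi^*\xi\ne0.\tag{1.17}$$

*Coordinates.* Choose finitely many functions $\chi'_k\ge0$ on $\mathcal M$, of multiplicity at most $2N'+3$, with $\max_k\chi_k'=1$. Choose them so that a covering $\hat{\mathcal M}$ has a section near the support of each. Using these sections, define on $Y$
$$\Xi_{k,v'}(a,b)=\chi_k'(a)\,b_{v'},$$
where $v'$ runs over the vertices of the corresponding $\hat{\mathcal N}$. At most $C$ of these are nonzero at a point. So along the fibres of $E\to B$ we have $\sum|d\Xi_{k,v'}|^2\le C\varepsilon^2$.

Let $\mathcal O'$ be the open set of pairs $(a,w)$ with $\|w-\Xi(a,b)\|_\infty<2\tau$ for some $(a,b)\in Y$ with $o(a,b)>\theta_0/4$. To such a pair assign the normalized weights $\sum_k(w_{k,v'}-2\tau)_+$ on the lifted vertices. These define a point in the simplex of $b$, within distance $C\tau$ of $b$.

Fix $\tau$ so small that $C\tau<\theta_0/4$. We obtain a continuous map $\mathcal O'\to Y$ over $\mathcal M$. Pull $\omega_0$ back by this map, and then to the preimage $\mathcal O$ of $\mathcal O'$ in $B\times\mathbf R^d$. Call the result $\omega$.

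Choose a compact set in $\mathcal M$ whose interior contains the projection of $\operatorname{supp}\omega_0$. Let $E_0$ be the part of $\{o\ge\theta_0/2\}\subset E$ over this set. It is compact, and $(\partial E_0)[\tau]$ avoids the support of $\omega$. Linear homotopy in the simplices identifies $\int_{E_0}(\pi,\Xi)^*\omega$ with (1.17).

Proposition 1.7 now gives $\sigma/2\le C_pC\varepsilon^2/\tau^2$. This is false for small $\varepsilon$. ∎

*Proof of Theorem 0.2.* Fix $\varepsilon$ as in Proposition 1.8, together with $g$, $\Omega$ and $f$. Let $\Gamma=\pi_1(M)$.

The components of the preimages of the $U_v$ in the universal cover of $M$ form an order complex $\widetilde{\mathcal N}$. The group $\Gamma$ acts on it with finite stabilizers, by Section 1.6. A chain is determined by its smallest element and its image in $\mathcal N$, so $\widetilde{\mathcal N}/\Gamma=\mathcal N$. Hence
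$$H_n^\Gamma(\widetilde{\mathcal N};\mathbf Q)=H_n(\mathcal N;\mathbf Q).$$
The map $\phi$ lifts equivariantly. By Proposition 1.8, the image of $[M]$ in this equivariant homology group is zero. Mapping $\widetilde{\mathcal N}$ to a point proves (i).

For (ii), let $M'\to M$ be the covering associated with a subgroup $\Gamma'$. Let $F':M'\to S^n(1)$ be continuous and equal to a point $*$ outside a compact set. Suppose its leafwise Lipschitz constant for $g^F$ is much smaller than the reciprocal of the plaque diameters of $\Omega$.

Each component of the preimage of $U_v$ in $M'$ lies in the image of a lift of some $K\times\operatorname{supp}\lambda_k$. Since $F'$ is uniformly continuous, we may choose the $\lambda_k$ so that all these components have images of diameter less than $1/10$.

Send each vertex of $\widetilde{\mathcal N}/\Gamma'$ to a point in the corresponding image, choosing $*$ whenever possible. Extend by normalized linear combinations. Up to a compactly supported homotopy, $F'$ then factors through the proper map $M'\to\widetilde{\mathcal N}/\Gamma'$.

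By transfer from equivariant homology, $[M']$ maps to zero in the locally finite rational homology of $\widetilde{\mathcal N}/\Gamma'$. Therefore $\deg F'=0$. This proves (ii). ∎
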